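\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{constr}[thm]{Construction}

\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ev}{ev}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathfrak{d}}

\title{A Lefschetz Theorem for Rational Curves on Fano Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a smooth divisor on a smooth projective variety $X$. If $-(K_X+D)$ has degree at least $3$ on every rational curve, we prove that the families of free rational curves on $D$ and on $X$ are in bijection, in every class that meets $D$ positively. The divisor need not be general or ample. A version for complete intersections proves Geometric Manin's Conjecture for every smooth Fano complete intersection of index at least $3$ in a rational homogeneous space of Picard rank one, with analogues in higher Picard rank and in toric varieties. We also classify families of curves with prescribed contact along an ample divisor, the geometric counterpart of integral points.
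\end{abstract}

\maketitle

\section{Introduction}

Many Fano varieties are cut out by divisors in a variety whose rational curves are well understood. The Lefschetz hyperplane theorem then computes their curve classes, but it does not say how many families of rational curves represent each class. That question has mostly been studied one series of examples at a time, most relevantly for us by Jovinelly and Okamura in coindex $3$ \cite{JO}. This paper shows that families of free rational curves obey a Lefschetz theorem of their own. We work over $\CC$.

Let $X$ be a smooth projective variety and $\alpha\in N_1(X)_\ZZ$ a nonzero class. We write $\Free(X,\alpha)\subset\Mor(\PP^1,X,\alpha)$ for the open set of \emph{free} maps, those for which $f^*T_X$ is globally generated. For a smooth subvariety $Z\subset X$, we write $\Free(Z,\alpha)$ for the space of free maps to $Z$ whose class in $X$ is $\alpha$. For a divisor $L$ on $X$, set
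\[
\iota(L)=\inf\{L\cdot C \mid C\subset X \text{ a rational curve}\}.
\]

\begin{thm}\label{main1}
Let $X$ be a smooth projective variety, $D\subset X$ a smooth irreducible divisor, and $L=-(K_X+D)$. Suppose $D\cdot\alpha>0$.
\begin{enumerate}
\item If $\iota(L)\geq2$, every component of $\Free(X,\alpha)$ contains a component of $\Free(D,\alpha)$.
\item If $\iota(L)\geq3$, inclusion gives a bijection between the components of $\Free(D,\alpha)$ and those of $\Free(X,\alpha)$.
\end{enumerate}
\end{thm}

Both bounds are sharp (Example \ref{sharp}). The proof also handles several divisors at once, and yields the following.

\begin{thm}\label{main2}
Let $X$ be a rational homogeneous space or a smooth projective toric variety. Let $Z\subset X$ be a smooth complete intersection of ample divisors $D_1,\dots,D_c$ with $\dim Z\geq3$. In the toric case, assume that $Z$ meets the torus. Suppose $\iota(-K_X-\sum D_i)\geq3$. Then for every nonzero $\alpha\in\Nef_1(Z)_\ZZ$, the space $\Free(Z,\alpha)$ is nonempty and irreducible, and so is the general fiber of its evaluation map.
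\end{thm}

If $X$ is homogeneous of Picard rank one, the hypothesis says that $Z$ is Fano of index at least $3$. Theorem \ref{main2} therefore applies to every smooth hypersurface of degree at most $n-2$ in $\PP^n$. It also applies to linear sections of Grassmannians and spinor varieties, with no bound on the coindex. For all these varieties it settles the conjecture of Lehmann and Tanimoto, whose terms we recall in Section \ref{sec:gmc}.

\begin{conj}[Geometric Manin's Conjecture, \cite{LT,Tan}]\label{gmc}
Let $Z$ be a smooth Fano variety. For some $\alpha_0\in\Nef_1(Z)_\ZZ$, every class in $\alpha_0+\Nef_1(Z)_\ZZ$ is represented by exactly $|\Br(Z)|$ Manin components.
\end{conj}

\begin{cor}\label{corgmc}
Conjecture \ref{gmc} holds for every variety $Z$ as in Theorem \ref{main2}.
\end{cor}

Below index $3$, the method still gives Movable Bend-and-Break. We say that a Fano variety satisfies it \emph{with constant $Q$} if every free curve of anticanonical degree at least $Q$ deforms, as a stable map, to a union of two nonconstant free curves.

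\begin{thm}[Movable Bend-and-Break]\label{mbb}\leavevmode
\begin{enumerate}
\item Let $D$ be a smooth irreducible ample divisor on a smooth projective variety $X$ with $L=-(K_X+D)$ ample. Suppose $D$ satisfies Movable Bend-and-Break with constant $Q\geq2$. Then every free curve on $X$ of $L$-degree at least $Q$ deforms to a union of two nonconstant free curves.
\item Let $Z$ be a smooth complete intersection of index $2$ and dimension at least $3$ in a rational homogeneous space of Picard rank one. Every free curve on $Z$ deforms to a union of free lines. If the free lines form an irreducible family, then each sufficiently large degree contains exactly one component of free curves whose evaluation map has irreducible general fiber, and this is a Manin component.
\end{enumerate}
\end{thm}

Our last theorem concerns integral points. Call a map $f\colon\PP^1\to X$ with $f(\PP^1)\not\subset D$ \emph{log free} if $f^*T_X(-\log D)$ is globally generated. Fixing the support of $f^*D$ gives the $S$-integral points of $X\setminus D$ over $\CC(t)$. Bounding its multiplicities from below gives Campana points.

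\begin{thm}\label{main3}
Let $D$ be a smooth irreducible ample divisor on a smooth projective variety $X$ with $\iota(-K_X-D)\geq2$. Let $M$ be a component of $\Free(X,\alpha)$. For every effective divisor $\dd$ of degree $D\cdot\alpha$ on $\PP^1$, the log free maps $f\in M$ with $f^*D=\dd$ form a nonempty, smooth, irreducible variety of dimension $-(K_X+D)\cdot\alpha+\dim X$.
\end{thm}

\begin{cor}\label{cormukai}
Let $X$ be a smooth Fano variety of coindex $3$, Picard rank one, and dimension $n\geq5$. Let $D$ be any smooth fundamental divisor. For every nonzero effective divisor $\dd$ on $\PP^1$, the space of maps $f\colon\PP^1\to X$ with $f^*D=\dd$ has exactly one component whose general member is log free. If $n\geq6$, this space is irreducible.
\end{cor}

Irreducibility of spaces of rational curves was known for homogeneous spaces \cite{Tho,KP} and for general hypersurfaces of index at least $3$ \cite{HRS,BK,RY}. Results valid for \emph{every} smooth member of a family include cubics \cite{CS}, hypersurfaces whose dimension is exponential in the degree \cite{BV,BS}, Fano threefolds \cite{BLRT,BJ}, and varieties of coindex $2$ and $3$ \cite{Oka,JO}. These papers use either the circle method or an induction that starts from a classification of low degree curves. On an arbitrary rationally connected variety, Hu and Wu \cite{HW} and Beraldo \cite{Ber} compare rational curves with topology, up to algebraic equivalence or after gluing on further curves. Our results need no such stabilization and no low degree classification.

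The idea is as follows. Maps sending $\infty$ to a fixed point $z$ have an affine cone as a partial compactification. The maps into $D$ are cut out of this cone by exactly $D\cdot\alpha$ equations, so Grothendieck's connectedness theorem applies. We take $z$ very general \emph{in $D$}. Every limit then has a free main component, so families of unexpectedly large dimension never enter the argument.

The cone is the based form of the quasi-map space of Drinfeld and Givental \cite{FM,Giv}. Raising the order of contact at a point until the curve falls into the divisor is an idea of Gathmann \cite{Gat}; related constructions appear in \cite{CZ,JLR}. Irreducibility of spaces of curves is deduced from connectedness and smoothness in codimension one in \cite{Min} and \cite[Section 7]{JO}.

We do not prove Conjecture \ref{gmc} in general. In particular, we obtain no uniqueness statement in index one. Unlike \cite{JO}, Theorems \ref{main1} and \ref{main2} say nothing about non-dominant families.

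\subsection{Outline}
Section \ref{sec:prelim} collects deformation theory and the connectedness theorem. Section \ref{sec:gmc} gives a criterion for a component to be Manin. Section \ref{sec:cone} proves a pointed Lefschetz theorem. Section \ref{sec:mbb} proves Theorem \ref{mbb}, and Section \ref{sec:log} treats prescribed contact. The remaining statements above are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Let $X$ be smooth and projective of dimension $n$. We use the following facts from \cite[II.3, II.7]{Kol}. The space $\Free(X,\alpha)$ is smooth, and so is the evaluation map $\ev(f)=f(\infty)$. Thus the fiber $\Free_z(X,\alpha)=\ev^{-1}(z)$ is smooth of pure dimension $-K_X\cdot\alpha$, and its irreducible and connected components agree. The non-free curves of bounded degree lie in a proper closed subset of $X$, so every rational curve through a very general point is free. A tree of free curves is unobstructed, and its nodes can be smoothed independently while fixing the image of one marked point.

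Suppose $Z=D_1\cap\dots\cap D_c$ is smooth of codimension $c$, and $D_i\cdot\alpha\geq0$ for all $i$. The normal bundle sequence shows that
\begin{equation}\label{incl}
\Free(Z,\alpha)\subset\Free(X,\alpha).
\end{equation}

\subsection{Curves and divisors}
Let $D\subset X$ be a smooth irreducible divisor and put $L=-(K_X+D)$. If $f(\PP^1)\not\subset D$ and $\dd=f^*D$, there is an exact sequence
\[
0\to f^*T_X(-\log D)\to f^*T_X\to\OO_\dd(\dd)\to0.
\]
The induced map on sections is the differential of $f\mapsto f^*D$. Hence this morphism is smooth at a log free map of class $\alpha$, and its fiber has dimension $L\cdot\alpha+n$. If moreover $\infty$ lies in $\dd$, then $\ev$ maps this fiber smoothly to $D$. This follows from global generation and the sequence
\begin{equation}\label{res}
0\to\OO_D\to T_X(-\log D)|_D\to T_D\to0.
\end{equation}
Sequence \eqref{res} also shows that a map $f\colon\PP^1\to D$ is free in $D$ exactly when $f^*T_X(-\log D)$ is globally generated.

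\begin{lem}\label{general}
Suppose $D$ is ample.
\begin{enumerate}
\item The non-free curves on $X$ of bounded degree lie in a closed subset that does not contain $D$.
\item Let $z\in D$ be very general. If $f(\infty)=z$ and $f^{-1}(D)\subset\{0,\infty\}$, then $f$ is log free.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An irreducible family of non-free curves sweeps out a proper irreducible subvariety. If that subvariety contains $D$, it equals $D$. The general member is then free in $D$, which contradicts \eqref{incl}.

(2) Fix a class and a divisor $\dd$ supported on $\{0,\infty\}$ and containing $\infty$. There are countably many choices. Let $T$ be a component of the set of maps with $f^*D=\dd$ that are not log free, and suppose $\ev(T)$ is dense in $D$. These curves sweep out an irreducible variety strictly containing $D$, hence all of $X$. Since $T$ is invariant under rescaling the source, $f\mapsto f(1)$ is dominant on $T$. By generic smoothness, $f^*T_X(-\log D)$ is generically generated by sections for general $f\in T$. On $\PP^1$ this implies global generation, a contradiction.
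\end{proof}

\subsection{Connectedness}
By a \emph{cone} we mean an affine scheme $\operatorname{Spec}A$, where $A$ is a finitely generated, nonnegatively graded algebra with $A_0=\CC$. Every irreducible component of a cone contains the vertex.

\begin{thm}[Grothendieck]\label{conn}
Let $C$ be an irreducible cone of dimension $m$. Let $V\subset C$ be the zero set of $r$ homogeneous functions of positive degree, with $m-r\geq1$. Every component of $V$ has dimension at least $m-r$. If $B\subset V$ is closed and $\dim B\leq m-r-2$, then $V\setminus B$ is connected.
\end{thm}

This is \cite[XIII, Th\'eor\`eme 2.1]{SGA} applied to the completion of $C_{\mathrm{red}}$ at the vertex; see also \cite[Chapter 19]{BrS}. The completion of a graded domain at its vertex is a domain. Completing therefore preserves the components of $V$ and the dimensions of their intersections.

\begin{lem}\label{meets}
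Let $P\to D$ be a smooth morphism of smooth irreducible varieties, and let $N\subset P$ be an irreducible subvariety dominating $D$. For general $z\in D$, the subvariety $N$ meets every component of the fiber $P_z$.
\end{lem}

\begin{proof}
Let $\widetilde D$ be the normalization of $D$ in the algebraic closure of $\CC(D)$ in $\CC(P)$. The morphism factors through $\widetilde D$. For general $z$, the components of $P_z$ are the fibers over the points of $\widetilde D_z$. Since $N$ dominates $\widetilde D$, its image contains $\widetilde D_z$ for general $z$.
\end{proof}

\section{Geometric Manin's Conjecture}\label{sec:gmc}

Let $Z$ be a smooth Fano variety. A component $M\subset\Mor(\PP^1,Z)$ is \emph{accumulating} if its general member lifts along a fixed \emph{breaking morphism} $Y\to Z$. Otherwise it is a \emph{Manin component}. Breaking morphisms are defined using Fujita's $a$-invariant; see \cite{LT} and \cite[Section 3]{JO}. We need only two of their properties: they are generically finite onto their image, and they are not birational.

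\begin{lem}\label{split}
Let $M$ be a component of $\Free(Z,\alpha)$, with $\alpha$ in the interior of $\Nef_1(Z)$. Let $Y\to Z$ be a finite surjection from a normal irreducible variety. If its pullback along a general $f\in M$ has trivial monodromy, then $Y=Z$.
\end{lem}

\begin{proof}
Suppose $Y\neq Z$. Since $Z$ is simply connected, purity shows that the branch locus is a nonzero divisor. The class $\alpha$ is positive on it. The map $M\times\PP^1\to Z$ is smooth, so a general $f$ meets this divisor transversally and avoids any given subset of codimension two. The local monodromy at an intersection point is then nontrivial.
\end{proof}

\begin{prop}\label{manin}
Let $M$ and $\alpha$ be as in Lemma \ref{split}. If the general fiber of $\ev\colon M\to Z$ is irreducible, then $M$ is a Manin component.
\end{prop}

\begin{proof}
Suppose the general member of $M$ lifts along a breaking morphism. Since $M$ is a dominant family, that morphism is dominant of degree at least $2$. Replace it by the finite part $Y\to Z$ of its Stein factorization. The fiber product $M\times_ZY$ is irreducible, being smooth over $Y$ with irreducible general fiber. It is also finite over $M$. The pairs $(f,\tilde f(\infty))$, where $\tilde f$ lifts $f$, form a constructible subset that dominates $M$. This subset is therefore dense. So a general $f$ has a lift through every point of $Y$ over $f(\infty)$, contradicting Lemma \ref{split}.
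\end{proof}

\section{Cones of Pointed Rational Curves}\label{sec:cone}

\begin{constr}\label{cone}
Fix $z\in X$. Embed $X\subset\PP^N$ by a very ample divisor $H$, with coordinates in which $z=(1:0:\dots:0)$. Put $d=H\cdot\alpha$. Let $\Aff_d$ be the affine space of tuples of polynomials $u=(u_0,\dots,u_N)$ in which $u_0$ is monic of degree $d$ and $\deg u_i<d$ for $i>0$. Let $\Gm$ act by
\[
(c\cdot u)(t)=c^d\,u(t/c).
\]
The coefficient of $t^{d-k}$ has weight $k$, so $\Aff_d$ is a cone.

Each $u$ factors uniquely as $u=b\cdot f_u$, where $b$ is the monic greatest common divisor of the $u_i$. The factor $f_u$ is a morphism $\PP^1\to\PP^N$, possibly constant, with $f_u(\infty)=z$. We call the roots of $b$ the \emph{base points} of $u$. The point $\infty$ is never a base point.

A component $W$ of $\Free_z(X,\alpha)$ is a $\Gm$-invariant locally closed subset of $\Aff_d$. Its closure $\overline W$ is an irreducible cone of dimension $-K_X\cdot\alpha$.
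\end{constr}

\begin{lem}\label{limit}
Suppose $u\in\overline W$ has exactly $j$ distinct base points. Then some one-parameter family in $W$ converges to a stable map obtained from $f_u$ by attaching a nonconstant tree of rational curves at each base point, and stabilizing. In particular, for any divisor $L$ with $\iota(L)\geq0$,
\[
\deg f_u^*L\leq L\cdot\alpha-j\,\iota(L).
\]
\end{lem}

\begin{proof}
Choose a smooth pointed curve $(T,0)\to(\overline W,u)$ that sends $T\setminus\{0\}$ into $W$. The ideal $(u_0,\dots,u_N)$ on $T\times\PP^1$ vanishes exactly at the base points in the central fiber. These are isolated points of a smooth surface, so the ideal is not principal there. Hence they are exactly the indeterminacy points of $T\times\PP^1\dashrightarrow X$. Resolve them and pass to the stable limit.
\end{proof}

Let $D$ be an effective divisor through $z$. Write a local equation $s$ of $D$ as a power series in the $x_i/x_0$, and expand at infinity:
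\[
s(f_u(t))=\sum_{k\geq1}s_k(u)\,t^{-k}.
\]
Since $u_0$ is monic, $s_k$ is a polynomial on $\Aff_d$. It is homogeneous of weight $k$.

\begin{lem}\label{equations}
Suppose $e=D\cdot\alpha\geq0$, and let $u\in\overline W$. Then $f_u(\PP^1)\subset D$ if and only if $s_1(u)=\dots=s_e(u)=0$.
\end{lem}

\begin{proof}
Only one direction needs proof. Suppose $s\circ f_u$ is nonzero and vanishes to order at least $e+1$ at $\infty$. Choose a sequence $f_i\in W$ converging to $u$. Then $f_i\to f_u$ uniformly on a small disk around $\infty$. By Rouch\'e's theorem, $s\circ f_i$ is nonzero and has at least $e+1$ zeros in that disk for large $i$. This contradicts $\deg f_i^*D=e$.
\end{proof}

Now let $Z=D_1\cap\dots\cap D_c$ be smooth and connected of codimension $c$, where the $D_i$ are effective divisors. Put $L=-K_X-\sum D_i$, so that $L|_Z=-K_Z$. Assume $D_i\cdot\alpha\geq0$ for all $i$, and let $z\in Z$ be very general. For a component $W$ of $\Free_z(X,\alpha)$, set
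\[
V=\{u\in\overline W\mid f_u(\PP^1)\subset Z\}.
\]
Let $B\subset V$ be the closed set of tuples with a base point. Let $B_j\subset B$ be the set of those with exactly $j$ distinct base points.

\begin{lem}\label{dims}
Suppose $\iota(L)\geq1$.
\begin{enumerate}
\item $V$ is the zero set in $\overline W$ of $\dim\overline W-L\cdot\alpha$ homogeneous functions of positive degree.
\item $V\setminus B=W\cap\Free_z(Z,\alpha)$.
\item $\dim B_j\leq L\cdot\alpha-j(\iota(L)-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply Lemma \ref{equations} to each $D_i$.

(2) A point of $V\setminus B$ is a map to $Z$ of class $\alpha$ through $z$. It is free in $Z$ by the choice of $z$, and free in $X$ by \eqref{incl}. Since $W$ is closed in $\Free_z(X,\alpha)$, it lies in $W$. The other inclusion is clear.

(3) For $u\in B_j$, the map $f_u$ passes through $z$, so it is constant or free in $Z$. Its deformations in $Z$ that fix $f_u(\infty)$ therefore have dimension $\deg f_u^*L$. This is at most $L\cdot\alpha-j\,\iota(L)$ by Lemma \ref{limit}. The polynomial $b$ contributes $j$ further parameters.
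\end{proof}

\begin{thm}\label{pointed}
In this setting, let $W$ be a component of $\Free_z(X,\alpha)$. If $\iota(L)\geq2$, then $W$ contains a component of $\Free_z(Z,\alpha)$. If $\iota(L)\geq3$, it contains exactly one.
\end{thm}

\begin{proof}
By Theorem \ref{conn} and Lemma \ref{dims}(1), we have $\dim V\geq L\cdot\alpha$. If $\iota(L)\geq2$, then $\dim B\leq L\cdot\alpha-1$, so $V\setminus B$ is nonempty. By \eqref{incl} and Lemma \ref{dims}(2), it is a union of connected components of the smooth variety $\Free_z(Z,\alpha)$. If $\iota(L)\geq3$, then $\dim B\leq L\cdot\alpha-2$, so $V\setminus B$ is connected by Theorem \ref{conn}.
\end{proof}

\begin{lem}\label{ambient}
The space $\Free_z(X,\alpha)$ is nonempty and irreducible in each of the following cases.
\begin{enumerate}
\item $X$ is rational homogeneous and $\alpha\neq0$ is effective.
\item $X$ is toric, $z$ lies in the torus, and $\alpha\neq0$ is nonnegative on each invariant divisor.
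\end{enumerate}
\end{lem}

\begin{proof}
In both cases vector fields span $T_zX$, so all curves through $z$ are free. In case (1), $\Mor(\PP^1,X,\alpha)$ is nonempty and irreducible \cite{Tho,KP}. It is a homogeneous fiber bundle over the simply connected variety $X$, so its fibers are connected. In case (2), Cox's description \cite{Cox} identifies the space with a nonempty open set of tuples of monic polynomials. There is one polynomial of degree $E\cdot\alpha$ for each invariant prime divisor $E$.
\end{proof}

\section{Movable Bend-and-Break}\label{sec:mbb}

When $\iota(L)\leq2$, the set $B$ may have small codimension in $V$. Its general points then represent unions of free curves.

\begin{proof}[Proof of Theorem \ref{mbb}(1)]
Let $M$ be a component of $\Free(X,\alpha)$ with $L\cdot\alpha\geq Q$. The open set $\ev(M)$ meets $D$. So for very general $z\in D$, the component $M$ contains a component $W$ of $\Free_z(X,\alpha)$. Apply Section \ref{sec:cone} with $Z=D$. If $V\neq B$, then $M$ contains a curve that is free in $D$. It breaks in $D$ by hypothesis, and the pieces are free in $X$ by \eqref{incl}.

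Suppose $V=B$. Let $V_0$ be a component of $V$, so that $\dim V_0\geq L\cdot\alpha$. Suppose its general point $u=b\cdot f$ has $j$ distinct base points. Equality must then hold throughout the proof of Lemma \ref{dims}(3). Thus $\deg f^*L=L\cdot\alpha-j$, and the roots of $b$ can be moved arbitrarily within $V_0$ while $f$ stays fixed.

Move them to distinct points $t_1,\dots,t_j$ near $\infty$. By Lemma \ref{general}(1), every rational curve of $H$-degree at most $d$ through $f(t_i)$ is free. Each tree in Lemma \ref{limit} has $L$-degree $1$. So it has just one nonconstant component, which passes through $f(t_i)$ and is free. The limit is therefore a tree of free curves. Since $L\cdot\alpha\geq2$, at least two of its components are nonconstant. Smooth all nodes except one that separates two such components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mbb}(2)]
Let $X$ be the homogeneous space and $H$ the very ample generator of its Picard group, so that $L=2H$. Fix a very general $z\in Z$. Let $\mathcal M_d$ be the set of components of $\Free_z(Z,d)$. Attach two pointed curves to a contracted component carrying the marked point, and smooth the result. This operation makes $\mathcal M=\bigsqcup_{d\geq0}\mathcal M_d$ a commutative monoid; compare \cite[Section 5]{LT}. By Theorem \ref{pointed}, $\Free_z(Z,1)$ is nonempty. It has dimension $2$, so $\mathcal M_1=\{\ell_1,\dots,\ell_\nu\}$ is the finite set of lines through $z$.

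\emph{Step 1: the lines generate $\mathcal M$.} We use induction on $d\geq2$. If $\mathcal M_d$ has one element, that element is $d\ell_1$. Suppose it has more. Take $W=\Free_z(X,d)$, which is irreducible by Lemma \ref{ambient}. By Lemma \ref{dims}, the components of $V$ are the closures $\overline N$ of the $N\in\mathcal M_d$, and they meet only inside $B$. By Theorem \ref{conn}, each $\overline N$ meets another component in dimension at least $2d-1$.

The tuples in $V$ with $\deg b=k$ form a set of dimension at most $2d-k$. It follows that for some $N'\in\mathcal M_{d-1}$, the set $\overline N$ contains $(t-t_1)\cdot f$ for all $f\in N'$ and all $t_1\in\CC$. Take $t_1$ near $\infty$. By Lemma \ref{limit} applied to $Z$, the curves in $N$ degenerate to the union of $f$ and a line through $f(t_1)$. The family of pointed lines is finite and \'etale over a neighborhood of $z$. So we can slide this line to the marked point through free lines. This gives $N=N'+\ell_i$ for some $i$.

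Every component of $\Free(Z,d)$ contains curves through $z$, so the first assertion follows.

\emph{Step 2: the lines are stably equal.} As $z$ varies, monodromy acts on each $\mathcal M_d$, compatibly with addition. The components of $\Free(Z,d)$ correspond to orbits. Those with irreducible general fiber correspond to fixed elements. Assume now that the free lines form an irreducible family, so that the action on $\mathcal M_1$ is transitive.

Put $\omega=\ell_1+\dots+\ell_\nu$. Write $\ell\sim\ell'$ if $k\omega+\ell=k\omega+\ell'$ for some $k$. This equivalence relation is monodromy invariant. Its classes therefore form the fiber over $z$ of a normal irreducible finite cover $Y\to Z$. Suppose $\ell'$ is obtained by transporting $\ell$ along a loop in $\ell_1$, within the open set over which all lines are free. Then $\ell_1+\ell=\ell_1+\ell'$, so $\ell\sim\ell'$. Thus $Y$ has trivial monodromy over the general line, and $Y=Z$ by Lemma \ref{split}.

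Consequently there is a $k$ for which $k\omega+\ell_i$ does not depend on $i$. By Step 1, for $d\geq k\nu$ exactly one element of $\mathcal M_d$ lies in $k\omega+\mathcal M$. That element is fixed by monodromy.

\emph{Step 3: uniqueness.} The monoid algebra $\CC[\mathcal M]$ is Noetherian by Step 1. Let $y_i$ be the monomial corresponding to $\ell_i$. For any ideal $J$, the Artin--Rees lemma gives $(y_i^m)\cap J\subset y_i^kJ$ for large $m$. Applying this for $i=1,\dots,\nu$ in turn, we find an $m$ with
\[
(y_1^m)\cap\dots\cap(y_\nu^m)\subset(y_1^k\cdots y_\nu^k).
\]
An element of $\mathcal M_d$ with $d\geq m\nu$ lies in $m\ell_i+\mathcal M$ for some $i$. If it is fixed by monodromy, this holds for every $i$. It then lies in $k\omega+\mathcal M$, so it is the element found in Step 2. The corresponding component is Manin by Proposition \ref{manin}.
\end{proof}

Fano varieties of coindex $3$ have smooth fundamental divisors \cite{Mel}, and Fano threefolds satisfy Movable Bend-and-Break \cite{BLRT}. Theorem \ref{mbb}(1) therefore recovers Movable Bend-and-Break in coindex $3$, though with a weaker constant than \cite[Theorem 1.6]{JO}.

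\section{Curves with Prescribed Contact}\label{sec:log}

In this section $D$ is a smooth irreducible ample divisor, and $L=-(K_X+D)$ satisfies $\iota(L)\geq2$. Put $e=D\cdot\alpha$, and let $z\in D$ be very general.

\begin{prop}\label{logpointed}
Let $W$ be a component of $\Free_z(X,\alpha)$. Let $\dd$ be an effective divisor of degree $e$ that contains $\infty$. The log free maps $f\in W$ with $f^*D=\dd$ form a nonempty irreducible variety.
\end{prop}

\begin{proof}
\emph{Step 1: equations.} In Construction \ref{cone}, take $H=kD$ and choose $x_1$ with divisor $kD$. Choose a formal local equation $s$ of $D$ at $z$ with $s^k=x_1/x_0$. Set
\[
S(u)=s(f_u)\cdot u_0^{1/k}\in t^{e-1}\CC[[t^{-1}]],
\]
where $u_0^{1/k}=t^e+\cdots$. The coefficient of $t^{e-i}$ in $S$ is a homogeneous polynomial of weight $i$ on $\Aff_d$. On $\overline W$ we have $S^k=u_1$. For $u\in W$, the polynomial $u_1$ is a $k$th power, so $S(u)$ is a polynomial. By continuity, the same holds on $\overline W$.

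Write $\dd=m\cdot\infty+\sum_{i=1}^{e-m}a_i$ with $m\geq1$ and $a_i\in\CC$. Introduce variables $\lambda$ and $\tau$ of weights $m$ and $1$, and define
\[
Y=\Bigl\{(u,\lambda,\tau)\in\overline W\times\Aff^2 \Bigm| S(u)=\lambda\prod_{i=1}^{e-m}(t-\tau a_i)\Bigr\}.
\]
This is the zero set of $e$ homogeneous functions of positive degree on an irreducible cone of dimension $L\cdot\alpha+e+2$. Let $Y^\circ\subset Y$ be the open set where $u$ has no base point and $f_u^*T_X(-\log D)$ is globally generated. Its complement $B'$ is a cone.

\emph{Step 2: $\dim B'\leq L\cdot\alpha$.} Every component of $B'$ contains the vertex. It therefore suffices to show that $B'\cap\{\tau=0\}$ has dimension at most $L\cdot\alpha-1$.

If $\lambda=\tau=0$, then $f_u$ maps into $D$ and is free or constant. By \eqref{res}, such a point lies in $B'$ only if $u$ has a base point. Lemma \ref{dims}(3) then gives the bound.

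If $\tau=0$ and $\lambda\neq0$, then $u_1=\lambda^kt^{k(e-m)}$. Hence $b$ is a power of $t$, and $f_u^{-1}(D)\subset\{0,\infty\}$. By Lemma \ref{general}(2), $f_u$ is log free. So again such a point lies in $B'$ only if $u$ has a base point. The deformations of $f_u$ that fix $f_u^*D$ and $f_u(\infty)$ have dimension $\deg f_u^*L+1$. This is at most $L\cdot\alpha-1$ by Lemma \ref{limit}. Finally, $b$ and $f_u^*D$ take finitely many values, and $u$ determines $\lambda$.

By Theorem \ref{conn}, $Y^\circ$ is nonempty and connected.

\emph{Step 3: $Y^\circ$ is smooth over the $\tau$-line.} Let $(f,\lambda,\tau)\in Y^\circ$. Then $f$ is free in $X$, so $f\in W$. We check that the $e$ equations have independent differentials in the variables $(f,\lambda)$.

If $\lambda=0$, then $f$ is free in $D$. The differential of $S$ is the natural map
\[
H^0\bigl(f^*T_X(-\infty)\bigr)\to H^0\bigl(f^*\OO(D)(-\infty)\bigr).
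\]
It is surjective because $H^1(f^*T_D(-\infty))=0$.

If $\lambda\neq0$, let $\PP^{e-1}$ be the space of degree $e$ divisors containing $\infty$. By Section \ref{sec:prelim}, the morphism $g\mapsto(g^*D,g(\infty))$ from $\ev^{-1}(D)$ to $\PP^{e-1}\times D$ is smooth at $f$. So $dS$ is surjective modulo the line spanned by $S(f)$. The variable $\lambda$ accounts for that line.

Thus $Y^\circ$ is smooth and irreducible, and its fibers over the $\tau$-line have dimension $L\cdot\alpha+1$. The locus $\lambda=0$ has dimension $L\cdot\alpha$ in each fiber. Hence the open set $\lambda\tau\neq0$ is nonempty and irreducible. The $\Gm$-action identifies this open set with the product of $\Gm$ and the variety in the statement.
\end{proof}

\begin{prop}\label{noother}
Suppose every component of $\Mor(\PP^1,D)$ has a free general member. Then for each effective divisor $\dd$ of degree $e$, every component of the space of maps of class $\alpha$ with $f^*D=\dd$ has a log free general member.
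\end{prop}

\begin{proof}
Such a component $T$ has dimension at least $L\cdot\alpha+n$. With $H$ and $x_1$ as above, take its closure $\overline T$ in the projective space of tuples of binary forms of degree $d$. On $\overline T$, the form $u_1$ is a scalar multiple of a fixed form. So $\overline T\cap\{u_1=0\}$ is a hyperplane section, of dimension at least $L\cdot\alpha+n-1$.

Its points are products $b\cdot f$ with $f(\PP^1)\subset D$. The proof of Lemma \ref{limit} applies without change. Together with the hypothesis, it shows that the points with $j\geq1$ base points form a set of dimension at most
\[
(L\cdot\alpha-2j+n-1)+j<L\cdot\alpha+n-1.
\]
The non-free maps to $D$ of class $\alpha$ also form a set of dimension less than $L\cdot\alpha+n-1$. Hence $\overline T$ contains a free map to $D$. For this map $f^*T_X(-\log D)$ is globally generated, and that is an open condition.
\end{proof}

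\section{Proof of Main Theorems}\label{sec:proofs}

It remains to remove the marked point.

\begin{lem}\label{incidence}
Let $D$ be a smooth irreducible divisor with $\iota(-K_X-D)\geq2$ and $D\cdot\alpha>0$. Let $M$ be a component of $\Free(X,\alpha)$. Then $P=\{f\in M\mid f(\infty)\in D\}$ is irreducible and smooth over $D$, and it contains a free map to $D$.
\end{lem}

\begin{proof}
The space $P$ is nonempty because $D\cdot\alpha>0$, and it is smooth over $D$ because $\ev$ is smooth. So each component of $P$ contains a component of $\Free_z(X,\alpha)$ for very general $z\in D$. By Theorem \ref{pointed}, each component contains a free map to $D$.

Consider the smooth divisor
\[
\widetilde P=\{(f,p)\in M\times\PP^1\mid f(p)\in D\}.
\]
It is a $\mathrm{PGL}_2$-homogeneous bundle over $\PP^1$ with fiber $P$, so its components correspond to those of $P$. They are disjoint, and each contains an entire fiber $\{f\}\times\PP^1$. If there were at least two, each would miss a fiber of $M\times\PP^1\to M$ and so have degree zero on the fibers. But their degrees add up to $D\cdot\alpha>0$.
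\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By \eqref{incl}, each component of $\Free(D,\alpha)$ lies in a unique component of $\Free(X,\alpha)$. Part (1) now follows from Lemma \ref{incidence}.

For (2), suppose two components $N_1,N_2$ of $\Free(D,\alpha)$ lie in $M$. Both lie in $P$ and dominate $D$. Take $z\in D$ very general and a component $W$ of $P_z$. By Lemma \ref{meets}, both $N_1$ and $N_2$ meet $W$. By Theorem \ref{pointed}, $W\cap\Free_z(D,\alpha)$ is connected. Hence $N_1=N_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} and Corollary \ref{corgmc}]
The cone of curves of $X$ is spanned by finitely many rational curves, so $Z$ is Fano. By the Lefschetz hyperplane theorem, $Z$ is connected and $H_2(Z,\ZZ)=H_2(X,\ZZ)$.

Let $\alpha\in\Nef_1(Z)_\ZZ$ be nonzero. It is nonnegative on every effective divisor of $X$ that does not contain $Z$. So Lemma \ref{ambient} applies at a very general point $z\in Z$, and $D_i\cdot\alpha\geq0$. By Theorem \ref{pointed}, $\Free_z(Z,\alpha)$ is nonempty and irreducible. Every component of $\Free(Z,\alpha)$ dominates $Z$, so Theorem \ref{main2} follows.

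The group $H_2(X,\ZZ)$ is torsion free, so $\Br(Z)=H^3(Z,\ZZ)_{\mathrm{tors}}=0$. Choose $\alpha_0$ in the interior of $\Nef_1(Z)$. For $\alpha\in\alpha_0+\Nef_1(Z)_\ZZ$, the unique free component is Manin by Proposition \ref{manin}. Every other component is non-dominant, hence accumulating by \cite[Proposition 4.2]{LT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3} and Corollary \ref{cormukai}]
After a change of coordinate we may assume that $\dd$ contains $\infty$. Let $M(\dd)$ be the set of log free maps $f\in M$ with $f^*D=\dd$. By Section \ref{sec:prelim}, it is smooth of the stated dimension, and each of its components dominates $D$. It lies in the irreducible variety $P$ of Lemma \ref{incidence}.

Take $z\in D$ very general and a component $W$ of $P_z$. By Proposition \ref{logpointed}, $W\cap M(\dd)$ is nonempty and irreducible. By Lemma \ref{meets}, it meets every component of $M(\dd)$. This proves Theorem \ref{main3}.

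In Corollary \ref{cormukai} we have $-K_X-D=(n-3)D$, so $\iota(-K_X-D)\geq2$. By \cite[Theorem 1.1]{JO}, the maps of each positive degree to $X$ form an irreducible family whose general member is free. The first claim therefore follows from Theorem \ref{main3}. If $n\geq6$, the same result of \cite{JO} applies to $D$, and Proposition \ref{noother} gives the second claim.
\end{proof}

\begin{exmp}\label{sharp}
The bounds on $\iota$ cannot be lowered.
\begin{enumerate}
\item A quadric surface $D\subset\PP^3$ has $\iota(L)=2$. Its two rulings lie in the same family of lines on $\PP^3$, so Theorem \ref{main1}(2) fails.
\item A cubic surface $D\subset\PP^3$ has $\iota(L)=1$. It contains no free line, so Theorem \ref{main1}(1) fails.
\item A conic $D\subset\PP^2$ has $\iota(L)=1$. The maps of degree $2$ with $f^*D=4\cdot\infty$ form two log free families. One consists of double covers of tangent lines, and the other of smooth conics meeting $D$ in a single point. So Theorem \ref{main3} fails.
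\end{enumerate}
\end{exmp}

\end{document}
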